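\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nov}{\operatorname{Nov}}

\begin{document}
\title[Grothendieck's problem for special groups]{Homological finiteness properties and Grothendieck's problem for special groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20J05; Secondary 20E18, 20E26, 20F65}

\begin{abstract}
We show that a finite complex of projective modules over a finitely generated virtually RFRS group is contractible if it is acyclic with all finite coefficients. We deduce that Grothendieck's problem on profinite completions has a positive solution for virtually special groups, in particular for cubulated hyperbolic groups. We also show that the quotient of a virtually special group by a normal subgroup of type $FP_\infty$ is residually finite, so that the associated fibre products are separable, and that Poincar\'e duality is a profinite invariant of torsion-free virtually special groups.
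\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the finite quotients of groups with strong homological finiteness properties, and the limits they place on the fibre product construction. A group $G$ has type $FP_n$ when $\Z$ admits a resolution by projective $\Z G$-modules whose terms of degree at most $n$ are finitely generated. It has type $FP_\infty$ when this holds for all $n$, and type $FP$ when in addition its cohomological dimension is finite.

Given short exact sequences $N_1\to G_1\to Q$ and $N_2\to G_2\to Q$, their fibre product $P\leq G_1\times G_2$ consists of the pairs whose two coordinates have the same image in $Q$. The 1-2-3 Theorem \cite{BBMS,BHMS} gives conditions for $P$ to be finitely presented. Kuckuck \cite{Ku} conjectured a version in all dimensions, and Kochloukova and Lima \cite{KL} proposed its homological form: if $N_1$ is $FP_n$, both $G_i$ are $FP_{n+1}$ and $Q$ is $FP_{n+2}$, then $P$ is $FP_{n+1}$. Cohen and Shusterman \cite{CS} recently proved this for finitely presented $Q$, showed that it fails without that assumption, and deduced Kuckuck's conjecture.

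Much of the interest of such theorems comes from the construction of Rips \cite{Ri}, which writes any finitely presented group $Q$ as the quotient of a small cancellation group by a finitely generated normal subgroup. The fibre product then transfers the bad behaviour of $Q$ to a subgroup of a product of hyperbolic groups. This produced finitely presented subgroups with unsolvable membership problem \cite{BBMS}. Building on \cite{PT}, Bridson and Grunewald \cite{BG} used it to give a negative answer to the following question from \cite{Gr}.

\medskip
{\bf Grothendieck's Problem} {\it Let $u:H\to G$ be a homomorphism of finitely presented residually finite groups that induces an isomorphism $\widehat H\to\widehat G$ of profinite completions. Must $u$ be an isomorphism?}

\medskip
The answer is positive for certain targets $G$, such as $3$-manifold groups \cite{LR,Sun} and ascending HNN extensions of finitely generated free groups \cite{JL}.

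We call a group \emph{virtually special} if a subgroup of finite index is the fundamental group of a compact special cube complex \cite{HW}. This class contains the right-angled Artin groups and all cubulated hyperbolic groups, that is, those acting properly and cocompactly on a CAT(0) cube complex \cite{Ag2}. In the examples of Bridson and Grunewald the target $G$ is virtually special, by \cite{Wi,Ag2}. We show that in a counterexample $H$ and $G$ cannot both be virtually special, and that in this class there is no Rips construction with a kernel of type $FP_\infty$.

Both facts come from one result on chain complexes. It holds for the virtually RFRS groups of Agol \cite{Ag1}, which include all virtually special groups and their subgroups. The definitions are recalled in Section \ref{prelim}.

\medskip
{\bf Theorem A} {\it Let $G$ be a finitely generated virtually RFRS group and let $C$ be a bounded complex of finitely generated projective $\Z G$-modules. If $V\otimes_{\Z G}C$ is acyclic for every finite right $\Z G$-module $V$, then $C$ is contractible.}

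\medskip
In topological terms this is a Whitehead theorem for profinite equivalences of finite complexes, see Corollary \ref{whitehead}. Its first application solves Grothendieck's Problem for virtually special groups.

\medskip
{\bf Theorem B} {\it Let $u:H\to G$ be a homomorphism of residually finite groups that induces an isomorphism of profinite completions. If $H$ and $G$ are virtually special, then $u$ is an isomorphism. More generally, this holds if $H$ and $G$ are good groups of type $FP_\infty$ and $G$ is virtually RFRS of finite virtual cohomological dimension.}

\medskip
The next result concerns the short exact sequences from which fibre products are built. It follows from a version of Theorem A for complexes of type $FP_n$.

\medskip
{\bf Theorem C} {\it Let $N\to G\to Q$ be a short exact sequence of groups, where $G$ is finitely generated and virtually RFRS, of virtual cohomological dimension $d<\infty$, and $N$ is of type $FP_d$. Then $Q$ is residually finite, its infinite cyclic subgroups are undistorted and its polycyclic subgroups are virtually abelian.}

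\medskip
One cannot replace $FP_d$ by $FP_{d-1}$: in the Rips construction $G$ is virtually special, $d=2$, $N$ is of type $FP_1$ and $Q$ is any finitely presented group. For fibre products we obtain the following.

\medskip
{\bf Corollary D} {\it Let $P$ be the fibre product of $N_1\to G_1\to Q$ and $N_2\to G_2\to Q$, where $G_1$ is virtually special of virtual cohomological dimension $d$ and $N_1$ is of type $FP_d$. Then $P$ is separable in $G_1\times G_2$. If $G_2$ is finitely generated, the membership problem for $P$ is solvable.}

\medskip
Theorem A also gives information when an isomorphism of completions is not induced by a homomorphism.

\medskip
{\bf Theorem E} {\it Let $G$ and $\Gamma$ be torsion-free virtually special groups with $\widehat G\cong\widehat\Gamma$. If $\Gamma$ is a Poincar\'e duality group of dimension $n$, then so is $G$.}

\medskip
We end with a word on the method and its sources. The main input is Kielak's virtual fibring theorem \cite{Ki}, in the form for chain complexes over any field due to Fisher \cite{Fi}, together with a theorem of Jaikin-Zapirain \cite{JZ}. The link between Novikov homology and finiteness properties of kernels goes back to Bieri and Renz \cite{BR}, Sikorav and Ranicki \cite{Ra}. The accompanying shift of degree in cohomology is used in \cite{HK,Fi2}. The closest result in spirit known to us is that of Friedl and Vidussi \cite{FV}, who use the RFRS condition to recognise fibred $3$-manifolds from finite quotients. The new step here is to restrict a complex to the kernel of a virtual fibration and then induce it back. This preserves both finiteness and acyclicity with finite coefficients, while lowering the degree by one, so the fibring theorem can be applied repeatedly.

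\section{Preliminaries on chain complexes and RFRS groups}\label{prelim}

\subsection{Preliminaries on complexes of type $FP_n$}
Let $S$ be a ring with $1$. Complexes consist of left $S$-modules. For a complex $C$, a right module $M$ and a left module $W$ we write
$$H_i(C;M)=H_i(M\otimes_SC),\qquad H^i(C;W)=H^i(\Hom_S(C,W)).$$

{\bf Definition.} {\it A projective complex is a complex $C$ of projective modules with $C_i=0$ for $i<0$. It is of type $FP_n$ if $C_i$ is finitely generated for $i\leq n$.}

\begin{lemma}\label{low}
Let $C$ be a projective complex with $H_i(C)=0$ for $i<m$. Then, for all modules $M$ and $W$, we have $H_i(C;M)=0=H^i(C;W)$ for $i<m$, and $H_m(C;M)\cong M\otimes_SH_m(C)$.
\end{lemma}

\begin{proof}
If $H_0(C)=0$, then $C_1\to C_0$ splits, so $C$ is the direct sum of a contractible complex and a projective complex that vanishes in degree $0$. Repeating this, we may assume that $C_i=0$ for $i<m$. The claims follow, the last by right exactness of the tensor product.
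\end{proof}

The next lemma is the form for complexes of the Bieri--Eckmann criterion, see \cite{Br1}. We include the proof, since the range of degrees matters.

\begin{lemma}\label{product}
Let $C$ be a projective complex and $n\geq0$. For a family $(M_\alpha)$ of right modules consider the natural maps
$$\mu_i:H_i\Big(C;\prod M_\alpha\Big)\longrightarrow\prod H_i(C;M_\alpha).$$

a) If $C$ is of type $FP_n$, then $\mu_i$ is bijective for $i<n$ and surjective for $i=n$.

b) If the conclusion of a) holds for every family of copies of $S$, then $C$ is homotopy equivalent to a complex of free modules of type $FP_n$.
\end{lemma}

\begin{proof}
Part a) holds because $-\otimes_SC_i$ commutes with direct products for $i\leq n$.

For b), let $0\leq m\leq n$. Suppose that we have a complex $F$ of finitely generated free modules, concentrated in degrees $0,\dots,m-1$, and a chain map $F\to C$ whose cone $K$ has $H_i(K)=0$ for $i<m$. For $m=0$ take $F=0$. Apply the four lemma to
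$$H_m(C;-)\to H_m(K;-)\to H_{m-1}(F;-)\to H_{m-1}(C;-).$$
It shows that $\mu_m$ is surjective for $K$ and any family of copies of $S$. By Lemma \ref{low}, the map $(\prod S)\otimes_SH_m(K)\to\prod H_m(K)$ is surjective. Indexing the product by the elements of $H_m(K)$, we see that $H_m(K)$ is finitely generated. So we can kill $H_m(K)$ by adding finitely many free generators to $F$ in degree $m$.

Above degree $n$ we continue with free modules of arbitrary rank. The result is a quasi-isomorphism of projective complexes, hence a homotopy equivalence.
\end{proof}

\subsection{Preliminaries on RFRS groups and Novikov homology}
A group $G$ is \emph{RFRS} if it has a descending chain $G=G^{(0)}\geq G^{(1)}\geq\cdots$ of normal subgroups of finite index, with trivial intersection, such that $G^{(j+1)}$ contains the kernel of $G^{(j)}\to H_1(G^{(j)};\Q)$ for all $j$. This property passes to subgroups. Virtually special groups are virtually RFRS \cite{Ag1,HW}.

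Let $k$ be a field and $\chi:G\to\R$ a non-zero homomorphism. The Novikov ring $\Nov(G,\chi)$ consists of the formal sums $\sum a_gg$, with $a_g\in k$, such that for each $r\in\R$ only finitely many $g$ satisfy $a_g\neq0$ and $\chi(g)\leq r$. We use the following two theorems.

\begin{theorem}[{\cite[Cor.~1.3, Prop.~4.4]{JZ}}]\label{jaikin}
Let $G$ be a finitely generated RFRS group. Then $kG$ has a Hughes-free division ring of fractions $\mathcal D_{kG}$, and it is universal. In particular, the rank over $\mathcal D_{kG}$ of a matrix with entries in $kG$ is at least the rank over $k$ of its image under the augmentation.
\end{theorem}

\begin{theorem}[{\cite[Thm.~5.2]{Ki} for $k=\Q$, \cite[Thm.~5.2]{Fi} in general}]\label{kielak}
Let $G$ be a non-trivial finitely generated RFRS group. Let $C$ be a complex of free $kG$-modules of type $FP_n$ with $H_i(C;\mathcal D_{kG})=0$ for $i\leq n$. Then there are a subgroup $H$ of finite index and a non-empty open set $U\subseteq\Hom(H,\R)\setminus\{0\}$, invariant under multiplication by non-zero scalars, such that
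$$H_i(\Nov(H,\chi)\otimes_{kH}C)=0\quad\text{for all }i\leq n\text{ and }\chi\in U.$$
\end{theorem}

\begin{cor}\label{fibring}
Let $G$ be a non-trivial finitely generated RFRS group, and let $C$ be a complex of free $kG$-modules of type $FP_n$ with $H_i(C;k)=0$ for $i\leq n$. Then there are a subgroup $H$ of finite index and an epimorphism $\chi:H\to\Z$ such that $H_i(\Nov(H,\pm\chi)\otimes_{kH}C)=0$ for $i\leq n$ and both signs.
\end{cor}

\begin{proof}
Discard the terms of $C$ above degree $n+1$, and keep only finitely many basis elements of $C_{n+1}$, enough that $H_n(C;k)$ remains zero. For $i\leq n$ the ranks over $k$ of the differentials $d_i$ and $d_{i+1}$ add up to the rank of $C_i$. Over $\mathcal D_{kG}$ each of the two ranks is at least as large, by Theorem \ref{jaikin}, and their sum is at most the rank of $C_i$. Hence $H_i(C;\mathcal D_{kG})=0$ for $i\leq n$, and the same holds for the original complex. Apply Theorem \ref{kielak}. The open set $U$ contains a rational homomorphism, which we rescale to have image $\Z$.
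\end{proof}

\subsection{Preliminaries on good groups}\label{good}
A group $G$ is \emph{good}, in the sense of Serre, if the natural map $H^i(\widehat G;V)\to H^i(G;V)$ is an isomorphism for every $i$ and every finite $G$-module $V$. Goodness passes to subgroups of finite index \cite{GJZ}. Virtually special groups are good \cite{Sch,MZ}. They are also residually finite, and they have a subgroup of finite index with a finite classifying space. So they are of type $FP_\infty$ and have finite virtual cohomological dimension.

\section{Detecting acyclicity with finite coefficients}

The following theorem is the core of the paper.

\begin{theorem}\label{main}
Let $k$ be a field, $G$ a finitely generated virtually RFRS group and $C$ a projective complex of type $FP_n$ over $kG$, where $n\geq0$. Suppose that $H_i(C;V)=0$ for all $i\leq n$ and all finite-dimensional right $kG$-modules $V$. Then
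$$H^i(C;kG)=0\quad\text{for all }i\leq n.$$
\end{theorem}

\begin{proof}
We argue by induction on $n$, in five steps.

{\bf Step 1.} Let $H$ have finite index in $G$. Then $C$ is of type $FP_n$ over $kH$. It satisfies the hypothesis over $kH$, because $V\otimes_{kH}C=(V\otimes_{kH}kG)\otimes_{kG}C$. Moreover $\Hom_{kG}(C,kG)\cong\Hom_{kH}(C,kH)$, because $kG$ is coinduced from $kH$. So we may replace $G$ by $H$ whenever we wish.

Thus we may assume that $G$ is RFRS and, by Lemma \ref{product}, that $C$ is free. If $G$ is trivial, then $H^i(C;k)$ is dual to $H_i(C;k)$ and we are done. Otherwise, by Corollary \ref{fibring} and another passage to finite index, there is an epimorphism $\chi:G\to\Z$ such that the rings $\Lambda^{\pm}=\Nov(G,\pm\chi)$ satisfy
\begin{equation}\label{nov}
H_i(\Lambda^{\pm}\otimes_{kG}C)=0\quad\text{for }i\leq n.
\end{equation}

Put $\Lambda=kG$ and $\Lambda_0=k[\ker\chi]$, and fix $t\in G$ with $\chi(t)=1$. For a right $\Lambda_0$-module $M$ we have $M\otimes_{\Lambda_0}\Lambda=\bigoplus_{j\in\Z}Mt^j$. Let $M^\infty=\prod_{j\in\Z}Mt^j$, with the right action
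$$\Big(\sum m_jt^j\Big)g=\sum m_j\big(t^jgt^{-j-\chi(g)}\big)\,t^{j+\chi(g)}\qquad(g\in G).$$
Let $M^+$ and $M^-$ be the submodules of series in which the exponents $j$ are bounded below and above, respectively. There is an exact sequence of right $\Lambda$-modules, natural in $M$,
\begin{equation}\label{ses}
0\to M\otimes_{\Lambda_0}\Lambda\to M^+\oplus M^-\to M^\infty\to0.
\end{equation}
The action of $\Lambda$ on $M^\pm$ extends to an action of $\Lambda^\pm$. So (\ref{nov}) and Lemma \ref{low}, applied over the rings $\Lambda^\pm$, give
\begin{equation}\label{vanish}
H_i(C;M^\pm)=0\quad\text{and}\quad H^i(C;\Lambda^\pm)=0\quad\text{for }i\leq n.
\end{equation}

{\bf Step 2.} We claim that
\begin{equation}\label{shift}
H^i(C;\Lambda)\cong H^{i-1}(\Hom_{\Lambda_0}(C,\Lambda_0))\quad\text{for }i\leq n.
\end{equation}
For $M=\Lambda_0$ the sequence (\ref{ses}) is a sequence of $\Lambda$-bimodules
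$$0\to\Lambda\to\Lambda^+\oplus\Lambda^-\to\Lambda^\infty\to0,\qquad \Lambda^\infty=\prod_{j\in\Z}\Lambda_0t^j.$$
By (\ref{vanish}), the connecting map $H^{i-1}(C;\Lambda^\infty)\to H^i(C;\Lambda)$ is bijective for $i\leq n$. As a left $\Lambda$-module, $\Lambda^\infty$ is isomorphic to the coinduced module $\Hom_{\Lambda_0}(\Lambda,\Lambda_0)$: a series $y$ corresponds to the map sending $\lambda$ to the coefficient of $t^0$ in $\lambda y$. Hence $\Hom_\Lambda(C,\Lambda^\infty)\cong\Hom_{\Lambda_0}(C,\Lambda_0)$, which proves (\ref{shift}).

For $n=0$ this proves the theorem. From now on let $n\geq1$.

{\bf Step 3.} We claim that $C$, regarded as a complex of free $\Lambda_0$-modules, is homotopy equivalent to a complex $B$ of type $FP_{n-1}$ over $\Lambda_0$.

By (\ref{ses}) and (\ref{vanish}) there are isomorphisms, natural in $M$,
$$H_i(M\otimes_{\Lambda_0}C)=H_i(C;M\otimes_{\Lambda_0}\Lambda)\cong H_{i+1}(C;M^\infty)\quad\text{for }i\leq n-1.$$
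The functor $M\mapsto M^\infty$ commutes with direct products, and $C$ is of type $FP_n$ over $\Lambda$. So Lemma \ref{product} a), applied to the right-hand side, shows that the maps $\mu_i$ for $C$ over $\Lambda_0$ are bijective for $i<n-1$ and surjective for $i=n-1$. The claim follows from Lemma \ref{product} b).

{\bf Step 4.} Let $C'=\Lambda\otimes_{\Lambda_0}B$, a complex of type $FP_{n-1}$ over $\Lambda$. We claim that $H_i(C';V)=0$ for $i\leq n-1$ and every finite-dimensional right $\Lambda$-module $V$.

Let $R=k[z^{\pm1}]$, and let $g\in G$ act on $V\otimes_kR$ as $g\otimes z^{\chi(g)}$. The map $v\otimes g\mapsto vg\otimes z^{\chi(g)}$ is an isomorphism of right $\Lambda$-modules $V\otimes_{\Lambda_0}\Lambda\to V\otimes_kR$. Therefore
$$H_i(C';V)=H_i(V\otimes_{\Lambda_0}B)\cong H_i(V\otimes_{\Lambda_0}C)\cong H_i(C;V\otimes_kR).$$
Call the last group $A_i$, and let $i\leq n-1$. Since $(V\otimes_kR)\otimes_\Lambda C_i$ is a finitely generated module over the principal ideal domain $R$, so is $A_i$. For an irreducible $f\in R$, the exact sequence
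$$0\to V\otimes_kR\stackrel{f}{\longrightarrow}V\otimes_kR\to V\otimes_k(R/fR)\to0$$
embeds $A_i/fA_i$ in $H_i(C;V\otimes_k(R/fR))$. The coefficient module here is finite-dimensional, so this group is zero by hypothesis. Thus $A_i=fA_i$ for every irreducible $f$, which forces $A_i=0$.

{\bf Step 5.} By Step 4 and the inductive hypothesis, $H^i(C';\Lambda)=0$ for $i\leq n-1$. The complex $\Hom_\Lambda(C',\Lambda)=\Hom_{\Lambda_0}(B,\Lambda)$ has $\Hom_{\Lambda_0}(B,\Lambda_0)$ as a direct summand, and $B$ is homotopy equivalent to $C$ over $\Lambda_0$. Hence
$$H^i(\Hom_{\Lambda_0}(C,\Lambda_0))=0\quad\text{for }i\leq n-1.$$
Together with (\ref{shift}), this completes the induction.
\end{proof}

\begin{cor}\label{field}
Let $k$ be a field, $G$ a finitely generated virtually RFRS group and $C$ a bounded complex of finitely generated projective $kG$-modules. If $V\otimes_{kG}C$ is acyclic for every finite-dimensional right $kG$-module $V$, then $C$ is contractible.
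\end{cor}

\begin{proof}
After a shift of degrees, Theorem \ref{main} applies for every $n$. So $C^*=\Hom_{kG}(C,kG)$ is a bounded acyclic complex of projective right modules, and is therefore contractible. Hence so is $C\cong C^{**}$.
\end{proof}

We can now prove Theorem A.

\begin{theorem}\label{integral}
Let $G$ be a finitely generated virtually RFRS group and $C$ a bounded complex of finitely generated projective $\Z G$-modules. If $V\otimes_{\Z G}C$ is acyclic for every finite right $\Z G$-module $V$, then $C$ is contractible.
\end{theorem}

\begin{proof}
By Corollary \ref{field}, $\F_p\otimes_\Z C$ is acyclic for every prime $p$. So multiplication by $p$ is bijective on $H_*(C)$, and $H_*(C)\cong H_*(\Q\otimes_\Z C)$.

Let $V$ be a finite-dimensional right $\Q G$-module. As $G$ is finitely generated, $V$ contains a $G$-invariant $\Z[1/m]$-lattice $L$ for some $m\geq1$. Take a prime $p$ not dividing $m$. Since $L/pL$ is finite, multiplication by $p$ is bijective on the finitely generated $\Z[1/m]$-modules $H_i(C;L)$. These modules are therefore finite, and $H_i(C;V)=\Q\otimes_\Z H_i(C;L)=0$. By Corollary \ref{field} again, $\Q\otimes_\Z C$ is acyclic. So $C$ is acyclic and, being a bounded complex of projectives, contractible.
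\end{proof}

{\bf Remark.} Residual finiteness is not enough for Theorem A. Let
$$G=\langle a,b\mid bab^{-1}=a^6\rangle\quad\text{and}\quad x=a^2-a+1.$$
In every finite quotient of $G$ the order of $a$ is prime to $6$. If $v$ lies in a finite module and $vx=0$, then $va^6=v$, so $va=v$ and $v=vx=0$. Thus the complex $\Z G\to\Z G$ given by right multiplication by $x$ is acyclic with all finite coefficients. It is not acyclic, since $a$ has infinite order.

\begin{cor}\label{whitehead}
Let $f:X\to Y$ be a map of finite connected CW complexes, with $\pi_1X$ residually finite and $\pi_1Y$ virtually RFRS. Suppose that $f$ induces an isomorphism on the profinite completions of the fundamental groups, and on homology with coefficients in every finite $\pi_1Y$-module. Then $f$ is a homotopy equivalence.
\end{cor}

\begin{proof}
We may take $f$ to be cellular. Let $X'\to X$ be the pullback of the universal cover $\widetilde Y\to Y$. By Theorem \ref{integral}, applied to the cone of the map of cellular chain complexes, $X'\to\widetilde Y$ is a homology isomorphism. In particular $X'$ is connected, so $\pi_1f$ is surjective. It is injective because $\pi_1X$ embeds in its completion. So $X'$ is the universal cover of $X$, and Whitehead's theorem applies.
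\end{proof}

\section{Grothendieck's Problem}

By Section \ref{good}, the next result contains both parts of Theorem B.

\begin{theorem}\label{groth}
Let $H$ and $G$ be good, residually finite groups of type $FP_\infty$, where $G$ is virtually RFRS of finite virtual cohomological dimension. If $u:H\to G$ induces an isomorphism $\widehat H\to\widehat G$, then $u$ is an isomorphism.
\end{theorem}

\begin{proof}
As $H$ is residually finite, $u$ is injective, and we regard $H$ as a subgroup of $G$. Let $G_0\leq G$ be a subgroup of finite index and finite cohomological dimension. Then $G=HG_0$, and the inclusion $H\cap G_0\to G_0$ again induces an isomorphism of completions. So it suffices to treat this inclusion, and we may assume that $G$ and $H$ are of type $FP$.

Let $E\to\Z$ and $F\to\Z$ be finite resolutions by finitely generated projective modules over $\Z H$ and $\Z G$ respectively. The complex $\Z G\otimes_{\Z H}E$ is a projective resolution of $\Z[G/H]$. Lift the augmentation $\varepsilon:\Z[G/H]\to\Z$ to a chain map $\Z G\otimes_{\Z H}E\to F$, and let $C$ be its cone.

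Both groups are good and $\widehat H\to\widehat G$ is an isomorphism. Hence restriction $H^*(G;W)\to H^*(H;W)$ is an isomorphism for every finite $G$-module $W$. Taking $W=\Hom(V,\Q/\Z)$, we see by duality that $H_*(H;V)\to H_*(G;V)$ is an isomorphism for every finite right $G$-module $V$. In other words, $V\otimes_{\Z G}C$ is acyclic. By Theorem \ref{integral}, $C$ is acyclic. So $\varepsilon$ is an isomorphism, and $H=G$.
\end{proof}

\begin{cor}
a) If the image of an endomorphism of a virtually special group lies in no proper subgroup of finite index, then the endomorphism is an automorphism.

b) There is an algorithm that, given finite presentations of two virtually special groups and a homomorphism between them, decides whether it is an isomorphism.
\end{cor}

\begin{proof}
In a) the induced endomorphism of the completion is surjective. Finitely generated profinite groups are Hopfian, so Theorem \ref{groth} applies.

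For b), let $u:H\to G$ be given. Search for an inverse of $u$, and in parallel for a finite group $\Phi$ such that $u^*:\Hom(G,\Phi)\to\Hom(H,\Phi)$ is not bijective. If no such $\Phi$ exists, then $u$ induces an isomorphism of completions, so it has an inverse by Theorem \ref{groth}. Hence exactly one of the two searches succeeds.
\end{proof}

\section{Normal subgroups and fibre products}

For normal subgroups, Theorem \ref{main} allows us to replace the dimension of $G$ by a condition on the cohomology of the kernel. Type $FP_n$ over a field $k$ is defined using $kN$ in place of $\Z N$.

\begin{prop}\label{invert}
Let $N\to G\to Q$ be a short exact sequence with $G$ finitely generated and virtually RFRS. Suppose that $N$ is of type $FP_n$ over a field $k$ and that $H^m(N;kN)\neq0$ for some $m<n$. If $x\in kQ$ acts invertibly on every finite-dimensional left $kQ$-module, then $x$ has a right inverse in $kQ$.
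\end{prop}

\begin{proof}
Inducing a resolution of $k$ from $N$ to $G$, we obtain a projective resolution $E$ of the $kG$-module $kQ$, of type $FP_n$. For every left $kG$-module $W$ we have $H^i(E;W)=H^i(N;W)$. Lift right multiplication by $x$ on $kQ$ to a chain map $E\to E$, and let $C$ be its cone, which is of type $FP_n$. There is an exact sequence
\begin{equation}\label{cone}
\cdots\to H^i(C;W)\to H^i(N;W)\stackrel{x}{\longrightarrow}H^i(N;W)\to H^{i+1}(C;W)\to\cdots,
\end{equation}
where $x$ acts through the usual action of $Q$ on $H^i(N;W)$. Indeed, the two actions agree on $\Hom_{kG}(kQ,W)=W^N$, and hence on the derived functors.

If $W$ is finite-dimensional, then so is $H^i(N;W)$ for $i\leq n$, and $x$ acts invertibly on it. So $H^i(C;W)=0$ for $i\leq n$. Since $H^i(C;V^*)$ is dual to $H_i(C;V)$, the complex $C$ satisfies the hypothesis of Theorem \ref{main}. Therefore $H^{m+1}(C;kG)=0$, and by (\ref{cone}) the element $x$ acts surjectively on $H^m(N;kG)$.

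Write $kG=\bigoplus_{c\in Q}k[c]$, where $c$ is viewed as a coset of $N$. As $N$ is of type $FP_n$ over $k$,
$$H^m(N;kG)=\bigoplus_{c\in Q}H^m(N;k[c]),$$
and $q\in Q$ carries the summand indexed by $c$ isomorphically onto the summand indexed by $qc$. So $H^m(N;kG)\cong kQ\otimes_kH^m(N;kN)$ is a non-zero free $kQ$-module. It follows that $x\cdot kQ=kQ$.
\end{proof}

\begin{theorem}\label{normal}
Let $N\to G\to Q$ be a short exact sequence with $G$ finitely generated and virtually RFRS. Suppose that $N$ is of type $FP_n$ over $\Q$ and that $H^m(N;\Q N)\neq0$ for some $m<n$. Then

a) every $q\in Q$ of infinite order has $2$ as an eigenvalue in some finite-dimensional rational representation of $Q$;

b) $Q$ is residually finite;

c) infinite cyclic subgroups of $Q$ are undistorted;

d) polycyclic subgroups of $Q$ are virtually abelian.
\end{theorem}

\begin{proof}
a) The subring $\Q[q^{\pm1}]$ is a direct summand of $\Q Q$ as a left module over itself. So a right inverse of $q-2$ in $\Q Q$ would give one in $\Q[q^{\pm1}]$, which is impossible. Apply Proposition \ref{invert}.

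b) If $q$ has finite order $r>1$, then $x=1+q+\dots+q^{r-1}$ has no right inverse, since $(1-q)x=0$. By Proposition \ref{invert}, $x$ is singular in some finite-dimensional rational representation, and there $q$ acts non-trivially. Together with a), this shows that every non-trivial element of $Q$ survives in a linear quotient. Finitely generated linear groups are residually finite, by Malcev's theorem.

c) Let $\rho$ be as in a), and let $|\cdot|$ be a word length on $Q$. There is a constant $K>1$ with $2^j\leq\|\rho(q^j)\|\leq K^{|q^j|}$ for all $j\geq1$. So $|q^j|$ grows linearly.

d) Let $S\leq Q$ be polycyclic. The first Betti numbers of its subgroups are bounded by its Hirsch length. So there is a torsion-free subgroup $S_0$ of finite index in $S$ whose first Betti number is maximal among the subgroups of finite index. Suppose that $1\neq q\in[S_0,S_0]$, and let $\rho$ be as in a). By the Lie--Kolchin--Malcev theorem, a subgroup $S_1$ of finite index in $S_0$ is triangularisable over $\mathbb C$ in this representation. The surjection $H_1(S_1;\Q)\to H_1(S_0;\Q)$ is bijective by maximality. Hence a positive power of $q$ lies in $[S_1,S_1]$ and acts unipotently, which contradicts the choice of $\rho$. So $S_0$ is abelian.
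\end{proof}

\begin{proof}[Proof of Theorem C]
Over $\Q$, the group $N$ is of type $FP_d$ and has cohomological dimension $m\leq d$. Hence it is of type $FP_n$ over $\Q$ for all $n$, and $H^m(N;\Q N)\neq0$; see \cite[VIII.6]{Br2}, where the arguments apply to any coefficient ring. So Theorem \ref{normal} applies.
\end{proof}

\begin{proof}[Proof of Corollary D]
By Theorem C, $Q$ is residually finite. So the diagonal is closed in the profinite topology of $Q\times Q$, and its preimage $P$ is closed in that of $G_1\times G_2$. Since $G_1$ is finitely presented and $N_1$ is finitely generated, $Q$ is finitely presented. Being also residually finite, it has solvable word problem, and this decides membership of $P$.
\end{proof}

\section{Poincar\'e duality groups}

A group $\Gamma$ is a Poincar\'e duality group of dimension $n$, or a $PD_n$ group, if it is of type $FP$ and $H^i(\Gamma;\Z\Gamma)$ is infinite cyclic for $i=n$ and zero otherwise \cite[VIII.10]{Br2}. A torsion-free virtually special group is of type $FP$, by Serre's theorem on cohomological dimension. So Theorem E is a special case of the following.

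\begin{theorem}\label{pd}
Let $G$ be a good, virtually RFRS group of type $FP$, and let $\Gamma$ be a good $PD_n$ group with $\widehat G\cong\widehat\Gamma$. Then $G$ is a $PD_n$ group.
\end{theorem}

\begin{proof}
The groups $H^i(G;\Z G)$ do not change on passing to a subgroup of finite index. So, taking corresponding subgroups of index at most $2$, we may assume that $\Gamma$ is orientable.

{\bf Step 1.} Goodness gives isomorphisms $H^*(G;V)\cong H^*(\Gamma;V)$ for finite $\widehat G$-modules $V$, compatible with cup products. So for every prime $p$ we have $H^n(G;\F_p)\cong\F_p$ and $H^{n+1}(G;\F_p)=0$. Moreover, for every finite $\F_pG$-module $V$ and every $i\in\Z$, the pairing
\begin{equation}\label{pairing}
H^i(G;V)\times H^{n-i}(G;V^*)\to H^n(G;\F_p)
\end{equation}
is perfect.

The integral homology groups of $G$ are finitely generated. By the universal coefficient theorem, $H_n(G;\Z)$ is torsion-free, because $H_{n+1}(G;\F_p)=0$ for all $p$. It has rank one, because $H_n(G;\F_p)\cong\F_p$ for large $p$. Let $\zeta$ be a generator. Its image in $H_n(G;\F_p)$ is non-zero for every $p$.

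{\bf Step 2.} Since $H_{n-i}(G;V)$ is dual to $H^{n-i}(G;V^*)$, the perfectness of (\ref{pairing}) says that the cap product
\begin{equation}\label{cap}
\zeta\cap-:H^i(G;V)\to H_{n-i}(G;V)
\end{equation}
is bijective for every finite $\F_pG$-module $V$ and all $i$. By the five lemma and induction on the order of $V$, it is bijective for every finite $G$-module $V$.

{\bf Step 3.} We identify left and right modules by means of $g\mapsto g^{-1}$. Let $F\to\Z$ be a finite resolution by finitely generated projective $\Z G$-modules, and let $F^*=\Hom_{\Z G}(F,\Z G)$. A diagonal approximation carries $\zeta$ to an $n$-cycle of $F\otimes_{\Z G}F\cong\Hom_{\Z G}(F^*,F)$. This cycle is a chain map from $F^*$, with $F_i^*$ placed in degree $n-i$, to $F$. After tensoring with $V$ it induces (\ref{cap}), up to sign. By Step 2 and Theorem \ref{integral}, its cone is acyclic. Hence $H^i(G;\Z G)\cong H_{n-i}(F)$, which is $\Z$ for $i=n$ and zero otherwise.
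\end{proof}

In dimension three, Theorem E combines with known results to recognise the manifold.

\begin{cor}
Let $G$ be a torsion-free virtually special group with the same profinite completion as the fundamental group $\Gamma$ of a closed hyperbolic $3$-manifold. Then $G$ is the fundamental group of a closed hyperbolic $3$-manifold.
\end{cor}

\begin{proof}
The group $\Gamma$ is virtually special \cite{Ag2}, so $G$ is a $PD_3$ group by Theorem E. The first $\ell^2$-Betti number vanishes for $\Gamma$, and it is a profinite invariant of finitely presented residually finite groups \cite{BCR}. So it vanishes for $G$, and by the main theorem of \cite{Ki} a subgroup $G_0$ of finite index maps onto $\Z$ with finitely generated kernel. This kernel is a $PD_2$ group \cite{HK}, hence a closed surface group \cite{EL}. Thus $G_0=\pi_1M_0$ for a closed surface bundle $M_0$ over the circle.

Passing to a finite cover, we may assume that $G_0$ is normal in $G$, and that $M_0$ and the hyperbolic manifold given by the corresponding subgroup of $\Gamma$ are orientable. Among closed orientable aspherical $3$-manifolds, hyperbolicity is determined by the profinite completion \cite{WZ}. So $M_0$ is hyperbolic. By Mostow rigidity, conjugation on $G_0$ gives a homomorphism $G\to\operatorname{Isom}(\mathbb H^3)$ that extends the inclusion of the lattice $G_0$. Its kernel is finite, hence trivial, and its image is a torsion-free cocompact lattice.
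\end{proof}

\end{document}
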